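\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{The}{Theorem}[section]
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Def}[The]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\s}{\mathfrak{s}}
\renewcommand{\t}{\mathfrak{t}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\spinc}{\mathrm{Spin}^c}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hol}{hol}

\begin{document}

\title{Seiberg-Witten-Floer Homology and\\ Connected Sums of Arbitrary Length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the scalar curvature estimate and the adjunction inequality of Seiberg-Witten theory for connected sums of any number of symplectic 4-manifolds with $b^+>1$, provided each summand has a non-zero cup product on $H^1$. This determines the Yamabe invariant of every connected sum of irregular surfaces of general type.
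\end{abstract}

\tableofcontents

\section{Introduction and statement of results}

This paper applies Floer homology to a family of closed 4-manifolds whose Seiberg-Witten invariants all vanish. Manifolds are smooth and oriented, and closed 4-manifolds are connected.

Let $(X,g)$ be a closed Riemannian 4-manifold with scalar curvature $s_g$. For $c\in H^2(X,\R)$, let $c^+$ be the projection of $c$ to the self-dual harmonic forms. If $c$ is the first Chern class of a $\spinc$ structure with non-zero Seiberg-Witten invariant, then by Witten \cite{W} and LeBrun \cite{L1},
\begin{equation}\label{main}
\int_X s_g^2\,d\mu_g\ \geq\ 32\pi^2\,(c^+)^2\qquad\text{for every metric } g .
\end{equation}
This estimate computes the Yamabe invariants of complex surfaces of general type. It also implies the adjunction inequality.

The invariants vanish on a connected sum of two manifolds with $b^+>0$, and it is natural to ask whether (\ref{main}) survives all the same. Ishida and LeBrun \cite{IL} showed that it does for at most four symplectic summands with $b_1=0$ and $b^+\equiv 3 \pmod 4$, subject to a further congruence when there are four. They used the stable cohomotopy invariant of Bauer and Furuta \cite{BF,B}. Ishida and Sasahira \cite{IS} allowed $b_1>0$, again with congruence conditions and at most four summands. The restriction on the number of summands is inherent in that method: each summand contributes a factor of the Hopf map, which is nilpotent. See also \cite{FKM}.

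We remove both the restriction on the number of summands and the congruence conditions, for summands of the following kind.

\begin{Def}\label{def}
A closed 4-manifold $M$ is \emph{irregular} if the cup product $H^1(M,\R)\times H^1(M,\R)\to H^2(M,\R)$ is non-zero. When $b^+(M)>1$, a class $c\in H^2(M,\R)$ is an \emph{odd basic class} if $c^2=2\chi(M)+3\sigma(M)$ and the sum of the invariants $SW_M(\s)$, over all $\s$ with real Chern class $c$, is odd.
\end{Def}

Here $SW_M(\s)$ is the value of $U^{d(\s)/2}$ on the moduli space, where $d(\s)$ is its dimension and $U$ is the base point class. As usual, $M$ has \emph{simple type} if $SW_M(\s)=0$ whenever $d(\s)>0$. By Taubes \cite{T1,T2,T3}, a symplectic 4-manifold with $b^+>1$ has simple type, and its canonical class is an odd basic class. The negative of an odd basic class is another one. A K\"ahler surface is irregular exactly when $b_1>0$.

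\begin{The}\label{Theorem:1}
Let $X_1,\dots,X_m$ be irregular 4-manifolds of simple type with $b^+>1$, and let $c_i$ be an odd basic class of $X_i$. For any $k\geq 0$, put
\[
X=X_1\#\cdots\#X_m\#k(S^1\times S^3),\qquad c=c_1+\cdots+c_m .
\]
Then the estimate (\ref{main}) holds for $(X,c)$.
\end{The}

The first consequence concerns the Yamabe invariant $\mathcal Y$.

\begin{The}\label{Theorem:2}
Let $X_1,\dots,X_m$ be compact K\"ahler surfaces, at least one of general type, with minimal models $X_i^{\min}$. Suppose that each $X_i$ has a finite unramified cover with $p_g>0$ and $b_1>0$. Then for all $k\geq 0$,
\[
\mathcal Y\bigl(X_1\#\cdots\#X_m\#k(S^1\times S^3)\bigr)
=-4\pi\Bigl(2\sum_{i=1}^m c_1^2(X_i^{\min})\Bigr)^{1/2}.
\]
\end{The}

A surface of general type with $b_1>0$ has $p_g>0$, so the theorem covers every connected sum of such surfaces. For example, the sum of $m$ copies of a product of curves of genera $g_1,g_2\geq2$ has Yamabe invariant $-16\pi\sqrt{m(g_1-1)(g_2-1)}$.

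The other consequences are topological.

\begin{The}\label{Theorem:3}
Let $X$ and $c_1,\dots,c_m$ be as in Theorem \ref{Theorem:1}.
\begin{enumerate}
\item Every connected embedded surface $\Sigma\subset X$ with genus $g(\Sigma)\geq 1$ and $\Sigma\cdot\Sigma\geq 0$ satisfies
\[
2g(\Sigma)-2\ \geq\ \Sigma\cdot\Sigma+\sum_{i=1}^m|c_i\cdot\Sigma| .
\]
\item There are mutually homeomorphic symplectic 4-manifolds $E_1,E_2,\dots$, independent of $X$, such that the manifolds $E_j\#X$ represent infinitely many diffeomorphism types.
\end{enumerate}
\end{The}

We now describe the proof, and with it the plan of the paper. The starting point is the theory of Carey and Wang \cite{CW}. For a 3-manifold carrying no reducible monopoles, they construct a Floer homology with actions of $U$ and $H_1$, relative invariants for 4-manifolds with several ends, and a gluing formula. Section 2 reviews the version we need. In it the reducibles are removed by a non-exact perturbation, and we take the foundations from Kronheimer and Mrowka \cite{KM}.

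In Section 3 we choose a non-separating hypersurface $Y_i$ in each $X_i$, and pass to the infinite cyclic cover of $X$ dual to their union. This cover is a ladder: its $m$ rails are the cyclic covers of the $X_i$, and they are joined at regular intervals by spherical necks. We cut out $n$ periods of the ladder. When the necks are long, the monopoles on this piece come in tori of gluing parameters. Most of these parameters are holonomies around loops of the ladder. The remaining $m-1$ are the relative phases of the rails, and they are the reason that the usual invariants vanish. We show that these phases can be fixed at the ends of the rails, if each rail is fed with a Floer class annihilated by $U$. The resulting count is invariant and non-zero, so the piece carries a monopole for the lifted metric. This is Theorem \ref{existence}.

In Section 4 we estimate the curvature of this monopole. The contribution of the ends disappears when we divide by $n$ and pass to suitable limits. This proves Theorem \ref{Theorem:1}, and the other two theorems follow.

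Several ingredients have precedents.
\begin{itemize}
\item Long pieces of an infinite cyclic cover, with ends of negligible cost, were used by Kronheimer \cite{Kr} for $S^1\times M^3$. Finite covers of connected sums were used in \cite{KMT}.
\item The Seiberg-Witten invariant appears as a Lefschetz number in \cite{KM,Fr2}.
\item Cutting down by holonomies to absorb $S^1\times S^3$ summands goes back to \cite{OS}.
\item Our treatment of the phases is modelled on the mapping cone of $U$. That cone underlies the framed Floer homology of \cite{Bl}, and the connected sum formula for 3-manifolds of Bloom, Mrowka and Ozsv\'ath; see \cite{KLT}.
\end{itemize}

The method has two limits. It produces monopoles on pieces of a cover of $X$, and we do not claim that $X$ itself carries one. It also says nothing about sums of simply connected manifolds.

\section{Floer homology without reducibles: review}

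Our conventions are those of \cite{KM}. Thus $A^t$ is the connection induced on the determinant line by a $\spinc$ connection $A$, and $\rho$ is Clifford multiplication. All counting is modulo 2.

\subsection{Moduli spaces: index, flux and energy}

Let $Y$ be a closed Riemannian 3-manifold, possibly disconnected, with a $\spinc$ structure $\t$. Fix a closed real 2-form $h$ on $Y$ and a number $K>0$ such that
\begin{equation}\label{noreducible}
c_1(\t)+K[h]\neq 0\quad\text{in the real cohomology of each component of }Y .
\end{equation}
On each component we use the Chern-Simons-Dirac functional with the non-exact perturbation which replaces the curvature $F$ by $F-2\pi iKh$ \cite[\S29]{KM}. We add to it a gauge invariant function $f$ whose gradient $\q$ lies in a large Banach space of tame perturbations \cite[\S11.6]{KM}. Such an $f$ is a weighted sum of cylinder functions, each of which is bounded. After enlarging the weights which define the norm, we may assume that $f$ is bounded.

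We take $\q$ small and generic. By (\ref{noreducible}), the critical points are then irreducible. They are also non-degenerate and finite in number, and all spaces of trajectories between them are regular.

Let $W$ be a connected cobordism from $Y$ to $Y$. Suppose that $h$ is extended to a closed form on $W$ which is pulled back from $Y$ near both boundary parts. Put
\[
Z=\bigl((-\infty,0]\times Y\bigr)\cup W\cup\bigl([0,\infty)\times Y\bigr),
\]
write $t$ for the coordinate on the ends, and extend $h$ by pull-back. A set of \emph{data} $\D$ on $Z$ consists of:
\begin{itemize}
\item a metric which is the product metric for $|t|\geq1$;
\item a real self-dual form $\eta$ which equals $Kh^+$ for $|t|\geq 2$;
\item a perturbation $\p=\beta(t)\q+\beta_0(t)\p_0$ on the ends. Here $\beta=0$ for $|t|\leq1$ and $\beta=1$ for $|t|\geq 2$, the function $\beta_0$ is a bump supported in $1<|t|<2$, and $\p_0$ lies in the unit ball of the Banach space of perturbations.
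\end{itemize}
The monopole equations for $\D$ are
\begin{equation}\label{SW}
\tfrac12\rho\bigl(F^+_{A^t}-2\pi i\eta\bigr)-(\Phi\Phi^*)_0+\p^0(A,\Phi)=0,
\qquad D_A^+\Phi+\p^1(A,\Phi)=0 .
\end{equation}
Tameness gives a constant $C$, independent of $W$ and $\D$, such that on each slice of the ends
\begin{equation}\label{tame}
\|\p(A,\Phi)\|_{L^2(\{t\}\times Y)}\leq C\bigl(1+\|\Phi\|_{L^2(\{t\}\times Y)}\bigr).
\end{equation}

Let $a$ and $b$ be critical points on $Y$; this means one critical point on each component. We write $\M_z(a,b)$ for the moduli space of solutions with these limits. The label $z$ records a $\spinc$ structure on $Z$ which restricts to $\t$ on the ends, together with a relative homotopy class. All these solutions are irreducible. By unique continuation, they remain irreducible on every finite cylinder in the ends.

For a solution and a region $\Omega\subset Z$, set
\[
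I(\Omega)=-\frac1{4\pi^2}\int_\Omega F_{A^t}\wedge F_{A^t},\qquad
\nu(\Omega)=\frac{i}{2\pi}\int_\Omega F_{A^t}\wedge h .
\]
For $\Omega=Z$ these numbers depend only on $z$, and we write them $I(z)$ and $\nu(z)$. We call $\nu(z)$ the \emph{flux}. The formal dimension of $\M_z(a,b)$ is
\begin{equation}\label{index}
\ind(z)=\tfrac14\bigl(I(z)-2\chi(W)-3\sigma(W)\bigr)+\delta(a,b),
\end{equation}
where $\delta(a,b)$ does not depend on $W$ or $z$. The perturbed topological energy is
\begin{equation}\label{energy}
\E(z)=-\pi^2\bigl(I(z)+2K\nu(z)\bigr)+\epsilon(W,a,b),
\end{equation}
where $\epsilon$ does not depend on $z$ or on the data. Index, flux and energy are additive when a solution breaks, and a non-constant trajectory on $\R\times Y$ has positive energy.

The following facts are proved in \cite[\S24, \S29]{KM}, where $\eta=Kh^+$. Changing $\eta$ on a compact set adds a fixed smooth term to the equations. This only alters the constant in the energy inequality.

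\begin{Pro}\label{package}
\begin{enumerate}
\item For generic $\p_0$, all the spaces $\M_z(a,b)$ are regular. The same holds for the parametrized moduli spaces over the interior of a generic path of data.
\item Given a compact family of data and a number $E$, only finitely many classes $z$ with $\E(z)\leq E$ contain a solution, broken or unbroken. The space of broken solutions in each class is compact.
\item In the regular case, the compactification is a topological manifold with boundary along each stratum where a single trajectory has broken off on a single end.
\end{enumerate}
\end{Pro}

By (\ref{index}) and (\ref{energy}), lower bounds on the index and the flux give an upper bound on the energy.

\subsection{Floer homology: the $U$-map and the trace formula}\label{Floer}

In this subsection $Y$ is connected. Let $\Lambda$ be the Novikov field of series $\sum_\lambda r_\lambda T^\lambda$, with $\lambda\in\R$ and $r_\lambda\in\Z/2$, which have only finitely many non-zero terms above any given exponent. The \emph{degree} of a series is its largest exponent, and $\deg 0=-\infty$.

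Let $C(Y)$ be the $\Lambda$-vector space with the critical points as a basis. The differential $\partial$ counts unparametrized trajectories of index one, each with weight $T^{\nu}$. The homology $H(Y)$ has finite dimension over $\Lambda$. Counting solutions of index zero on $Z$, with the same weights, gives a map $F_W:H(Y)\to H(Y)$ which does not depend on the data.

Choose $p\in Y$. Let $\tau$ be a smooth complex function on the irreducible configurations over $[-1,1]\times Y$ such that
\[
\tau(u\cdot\gamma)=u(0,p)\,\tau(\gamma)
\]
for every gauge transformation $u$. Thus $\tau$ is a section of the base point line bundle. For a solution $\gamma$ on a cylinder, let $\tau^t(\gamma)$ be the value of $\tau$ on the restriction of $\gamma$ to $[t-1,t+1]\times Y$.

For generic $\tau$, define $U:C(Y)\to C(Y)$ by counting the parametrized trajectories of index two with $\tau^0=0$, with weight $T^\nu$. This is a chain map, and it induces the usual $U$-map on $H(Y)$; compare \cite[\S3.4]{CW} and \cite[\S4]{KMOS}.

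\begin{Pro}[{\cite[\S\S25--26, \S\S30--32]{KM}}]\label{trace}
\begin{enumerate}
\item The maps $U$ and $F_W$ commute on $H(Y)$. The composite $W^n$ of $n$ copies of $W$ induces the map $F_W^{\,n}$.
\item Let $M$ be the closed manifold obtained by identifying the two boundary components of $W$, and suppose that $b^+(M)>1$. Then for all $j\geq0$,
\[
\Tr\bigl(U^jF_W\bigr)=\sum_{\s|_Y=\t,\ d(\s)=2j}SW_M(\s)\,T^{\,c_1(\s)\cdot[h]} .
\]
\end{enumerate}
\end{Pro}

Part (2) is the gluing formula along a non-separating hypersurface. After stretching along $Y$, the monopoles on $M$ correspond to the monopoles on $Z$ whose two limits agree.

\section{Monopoles on cyclic covers of a connected sum}

Throughout this section $X$ and $c$ are as in Theorem \ref{Theorem:1}, and $K>0$ is fixed.

\subsection{The ladder and the choice of Floer classes}\label{ladder}

Since $X_i$ is irregular, it has a primitive class $\alpha_i\in H^1(X_i,\Z)$ whose product with some other class of degree one is non-zero in $H^2(X_i,\R)$. Let $Y_i\subset X_i$ be a connected hypersurface dual to $\alpha_i$. By Poincar\'e duality,
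\begin{equation}\label{restriction}
H^2(X_i,\R)\longrightarrow H^2(Y_i,\R)\quad\text{is non-zero.}
\end{equation}
Since $c_i$ is an odd basic class, we can choose a $\spinc$ structure $\t_i$ on $Y_i$ such that
\begin{equation}\label{odd}
\sum_{\s|_{Y_i}=\t_i,\ c_1(\s)=c_i}SW_{X_i}(\s)\equiv 1\pmod 2 .
\end{equation}

We have $H^2(X,\R)=\bigoplus_i H^2(X_i,\R)$. Call a class $[h]=\sum_i[h_i]$ \emph{admissible} if the following hold for every $i$:
\begin{itemize}
\item $c_1(\t_i)+K[h_i]|_{Y_i}\neq0$;
\item $c_1(\s)\cdot[h_i]\neq c_i\cdot[h_i]$ whenever $SW_{X_i}(\s)\neq0$ and $c_1(\s)\neq c_i$ in real cohomology.
\end{itemize}
By (\ref{restriction}) and the finiteness of the set of basic classes, these conditions exclude finitely many proper affine subspaces. So the admissible classes are dense. Fix one of them.

The manifold $X$ is obtained from the disjoint union of the $X_i$ by removing balls disjoint from the $Y_i$ and inserting $m-1+k$ necks $[0,1]\times S^3$. Represent the admissible class by a closed form $h$ which vanishes near the necks and is pulled back from $Y_i$ in a collar of each $Y_i$.

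Let $W_i$ be $X_i$ cut open along $Y_i$. Let $W$ be $X$ cut open along $Y=Y_1\sqcup\dots\sqcup Y_m$. The composite $W^n$ is a connected cobordism from $Y$ to $Y$, and it is a piece of an infinite cyclic cover of $X$. It is obtained from the rails $W_1^n,\dots,W_m^n$ by inserting
\[
N=n(m-1+k)
\]
necks. Let $Z_n$ be $W^n$ with cylindrical ends attached, and lift $h$ to it. The aim of this section is the following theorem.

\begin{The}\label{existence}
Suppose that regular data $\D_n$ on $Z_n$ are given for each power $n$ of $2$. Then there is a constant $C_0$ such that, for each of these $n$, the equations for $\D_n$ have a solution in a class $z$ with
\[
\ind(z)\geq0,\qquad \nu(z)\geq n\,c\cdot[h]-C_0 .
\]
\end{The}

We first find the Floer classes to be fed into the rails. Write $H_i=H(Y_i)$ and $F_i=F_{W_i}$, and let $U_i$ be the $U$-map of $Y_i$.

\begin{Lem}\label{classes}
For each $i$ there is a finite list of pairs, each consisting of a class $x\in\ker U_i\subset H_i$ and a linear functional $\xi$ on $H_i$, with the following property. For each power $n$ of $2$, some pair in the list satisfies
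\[
\deg\xi(F_i^{\,n}x)\geq n\,c_i\cdot[h_i].
\]
\end{Lem}

\begin{proof}
We omit the subscript on $H$, $F$ and $U$. By Proposition \ref{trace}, (\ref{odd}) and admissibility, the coefficient of $T^{c_i\cdot[h_i]}$ in $\Tr F$ is one. So $\deg\Tr F\geq c_i\cdot[h_i]$. Since $X_i$ has simple type, $\Tr(U^jF)=0$ for all $j\geq 1$.

Write $H=H'\oplus H''$, where $U$ is nilpotent on $H'$ and invertible on $H''$. Both summands are preserved by $F$. The projection onto $H''$ is a polynomial in $U$ without constant term. Hence $\Tr(F|_{H''})=0$.

Filter $H'$ by the subspaces $\ker U^j$. The map $U^j$ commutes with $F$, and it identifies $\ker U^{j+1}/\ker U^j$ with an $F$-invariant subspace $V_j$ of $\ker U$. Therefore
\[
\Tr F=\sum_j\Tr(F|_{V_j}).
\]
So one of these subspaces, say $V$, has $\deg\Tr(F|_V)\geq c_i\cdot[h_i]$.

Choose a basis $x^1,\dots,x^l$ of $V$, and functionals $\xi^1,\dots,\xi^l$ on $H$ which restrict to the dual basis. If $n$ is a power of $2$, then in characteristic two
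\[
\sum_{j}\xi^j(F^nx^j)=\Tr(F^n|_V)=\bigl(\Tr (F|_V)\bigr)^n .
\]
At least one term on the left therefore has degree at least $n\,c_i\cdot[h_i]$.
\end{proof}

\subsection{Framed moduli spaces: definition and invariance}

We begin with some auxiliary choices.

Let $\widehat Z_{n,i}$ be the $i$-th rail of $Z_n$ with each adjacent neck replaced by an end $[0,\infty)\times S^3$, where $S^3$ is round. Give it data with $\eta=Kh^+$ for which all moduli spaces are regular. Solutions are required to converge to the trivial solution on the spherical ends. They are irreducible because of the other two ends. Truncating the spherical ends and joining them gives data $\D_{n,L}$ on $Z_n$ with necks of length $L$. For each positive integer $L$, choose a generic path of data from $\D_n$ to $\D_{n,L}$.

The rails and necks of $Z_n$ are the vertices and edges of a connected graph. Choose a spanning tree. It omits
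\[
r=N-m+1
\]
edges. For each omitted edge choose a loop $\ell_j$ in $Z_n$ which crosses that neck once, and otherwise crosses only necks of the tree. Choose a point $o$ on the first rail and points $p_i\in Y_i$. Let $\pi_i$ be a path from $o$ to the point $(-3,p_i)$ on the $i$-th incoming end, crossing only necks of the tree. Let $\tau_i$ be a section for $(Y_i,p_i)$ as in Subsection \ref{Floer}.

For each $\spinc$ structure on $Z_n$, fix identifications with the $\t_i$ on the ends, and fix a connection $A_0^t$ on the determinant line. For a solution $\gamma=(A,\Phi)$, put
\[
\hol_j(\gamma)=\exp\Bigl(\tfrac12\int_{\ell_j}(A^t-A^t_0)\Bigr),\qquad
\phi_i(\gamma)=\exp\Bigl(\tfrac12\int_{\pi_i}(A^t-A_0^t)\Bigr)\,\tau_i^{-3}(\gamma).
\]
Then $\hol_j(\gamma)\in U(1)$ is gauge invariant, and $\phi_i(u\cdot\gamma)=u(o)\phi_i(\gamma)$. Both are therefore functions on the \emph{framed} moduli space $\widetilde\M_z(a,b)$, in which we divide only by gauge transformations with $u(o)=1$. This space has dimension $\ind(z)+1$.

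\begin{Def}\label{cutdown}
Fix $\zeta\in U(1)^r$. For $\kappa\in\{1,2,3\}^m$, the space $\N^\kappa_z(a,b)$ consists of a point $\gamma\in\widetilde\M_z(a,b)$, together with a time $t_i<-3$ for each $i$ with $\kappa_i=2$, subject to the following conditions:
\begin{itemize}
\item $\hol_j(\gamma)=\zeta_j$ for all $j$;
\item $\phi_i(\gamma)$ is a positive real number if $\kappa_i=1$;
\item $\tau_i^{t_i}(\gamma)=0$ if $\kappa_i=2$.
\end{itemize}
No condition is imposed on the $i$-th end if $\kappa_i=3$.
\end{Def}

Each $i$ with $\kappa_i\neq3$ lowers the dimension by one. So the formal dimension is
\begin{equation}\label{dimension}
\dim\N_z^\kappa(a,b)=\ind(z)-N+\#\{i:\kappa_i=3\}.
\end{equation}

We choose the $\tau_i$, and the points $\zeta$ for the various $n$, so that these conditions are cut out transversely. We require the same for the limiting conditions in which some of the $\phi_i$ vanish. This is to hold on the regular part of every moduli space, parametrized or not, for the data and paths chosen above. We also require transversality of the condition $\tau_i^t=0$ on the moduli spaces of $\widehat Z_{n,i}$, with $t\leq-3$ variable, and of the condition $\tau_i^0=0$ on those of $\R\times Y_i$, including the constant trajectories.

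These are countably many requirements. In each of them, each section $\tau_i$ is evaluated at most once, and the sections can be varied independently. So Sard's theorem provides such a choice. The $\tau_i$ do not depend on $n$, and we use them to define the chain maps $U_i$.

For every pair in the lists of Lemma \ref{classes}, fix a cycle representing $x$ and a cocycle representing $\xi$, and denote them by the same letters. Fix also a chain $y$ with $\partial y=U_ix$. Given a power $n$ of $2$, the lemma selects $x_i$, $y_i$ and $\xi_i$ for each $i$, with
\begin{equation}\label{cycles}
\partial x_i=0,\quad \partial y_i=U_ix_i,\quad \xi_i\circ\partial=0,\quad
\deg\xi_i(F_i^{\,n}x_i)\geq n\,c_i\cdot[h_i].
\end{equation}

Let $w^\kappa=\sum_a w^\kappa_a\,a$ be the element of $C(Y_1)\otimes\dots\otimes C(Y_m)$ whose $i$-th factor is $x_i$ if $\kappa_i\in\{1,2\}$, and $y_i$ if $\kappa_i=3$. For $b=(b_1,\dots,b_m)$, put $\xi_b=\prod_i\xi_i(b_i)$. Because the lists are finite, there is a constant $C_0$, independent of $n$, such that
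\begin{equation}\label{C0}
\deg(w^\kappa_a\,\xi_b)\leq C_0\qquad\text{for all }\kappa,a,b .
\end{equation}

For $\D=\D_n$ or $\D=\D_{n,L}$, let $G_\lambda(\D)\in\Z/2$ be the coefficient of $T^\lambda$ in
\begin{equation}\label{G}
\sum_{\kappa,a,b,z}\#\N^\kappa_z(a,b)\;w^\kappa_a\,\xi_b\,T^{\nu(z)} ,
\end{equation}
where the sum is over the spaces of formal dimension zero. Only classes with $N-m\leq\ind(z)\leq N$ and $\nu(z)\geq\lambda-C_0$ contribute to this coefficient. Their energy is at most some number $E=E(n,\lambda)$.

Say that $\D$ is \emph{$\lambda$-regular} if its moduli spaces of index at most $N$ and energy at most $E$ are regular. In that case $G_\lambda(\D)$ is a finite count, by Proposition \ref{package} and the dimension count in the next proof.

\begin{Pro}\label{invariance}
If $\D_{n,L}$ is $\lambda$-regular, then $G_\lambda(\D_n)=G_\lambda(\D_{n,L})$.
\end{Pro}

\begin{proof}
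For each term of (\ref{G}) which contributes to the coefficient of $T^\lambda$, form the parametrized version of $\N^\kappa_z(a,b)$ over the chosen path. It is a 1-manifold.

By Proposition \ref{package}, any sequence in it has a subsequence which converges to a broken solution. The limit consists of a central solution on $Z_n$ and trajectories on the ends. The functions $\hol_j$ and $\phi_i$ depend only on a compact part of $Z_n$, so they converge to their values on the central solution. A time $t_i$ either converges in $(-\infty,-3]$ or tends to $-\infty$. In the second case it marks a zero of $\tau_i$ on a trajectory over $\R\times Y_i$. By transversality, that trajectory has index at least two.

We count the dimension of the space in which the central solution lies. An unmarked trajectory lowers it by the index of the trajectory. A marked trajectory lowers it by the index minus one, since one condition is released. Each of the events $\phi_i=0$ and $t_i=-3$ lowers it by one, and so does arrival at an endpoint of the path. Every event therefore costs at least one dimension, and at most one event occurs. The ends of the 1-manifold are thus of the following kinds.
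\begin{enumerate}
\item[(a)] The parameter reaches an endpoint of the path.
\item[(b)] For some $i$, either $\kappa_i=1$ and $\phi_i$ becomes zero, or $\kappa_i=2$ and $t_i$ becomes $-3$.
\item[(c)] A trajectory of index one breaks off at an outgoing end.
\item[(d)] An unmarked trajectory of index one breaks off at the $i$-th incoming end.
\item[(e)] For some $i$ with $\kappa_i=2$, a trajectory of index two breaks off at the $i$-th incoming end and carries the marked zero with it.
\end{enumerate}
Conversely, each configuration in this list accounts for one end, modulo 2. For (a) and (b) this is transversality. For (c), (d) and (e), use the collar of Proposition \ref{package}(3). In case (e), measure the marked time relative to the departing trajectory. The defining conditions then extend continuously to the boundary of the collar, and they have a transverse zero there. So they have local degree one on the nearby levels of the collar.

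Now add up all the ends, with the weights in (\ref{G}).

The conditions $\phi_i=0$ and $\tau_i^{-3}=0$ are the same, and the types $\kappa_i=1$ and $\kappa_i=2$ carry the same chain $x_i$. So the ends (b) cancel in pairs.

Fix a central solution. The ends (c) with this central solution sum to zero, because $\xi_i\circ\partial=0$. The ends (d) with $\kappa_i\in\{1,2\}$ sum to zero, because $\partial x_i=0$.

There remain the ends (d) with $\kappa_i=3$, and the ends (e). In both cases the central solution is an isolated point of a parametrized space with no condition on the $i$-th end. For a fixed such point, with limit $a_i'$ on that end, the ends (d) contribute the coefficient of $a_i'$ in $\partial y_i$. The ends (e) contribute the coefficient of $a_i'$ in $U_ix_i$. These cancel by (\ref{cycles}).

Only the ends (a) are left, and they give $G_\lambda(\D_n)+G_\lambda(\D_{n,L})=0$.
\end{proof}

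\subsection{The gluing formula for the ladder}

We compute $G_\lambda$ when the necks are long. For this we use the standard compactness and gluing theorem along round spherical necks, in the unobstructed case of isolated irreducible solutions. A treatment which allows further cylindrical ends, and necks joining a component to itself, is given in \cite[Parts I and II]{Fr1}. Our perturbations vanish near the necks and play no part in the gluing.

\begin{Pro}\label{necks}
Fix $n$ and $E$. For all large $L$, the solutions for $\D_{n,L}$ with energy at most $E$ have the following properties.
\begin{enumerate}
\item None of them has index less than $N$, and those of index $N$ are regular.
\item The framed moduli spaces of index $N$ are disjoint unions of tori $U(1)^{N+1}$. There is one torus for each tuple $(\gamma_1,\dots,\gamma_m)$ of solutions of index zero on the $\widehat Z_{n,i}$ whose glued class has energy at most $E$. The flux of the torus is the sum of the fluxes of the $\gamma_i$.
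\item The coordinates $(u_0,u_1,\dots,u_N)$ on such a torus are the framing at $o$ and the gluing parameters of the necks. As $L\to\infty$, the corresponding solution approaches the configuration obtained by patching the $\gamma_i$ with these parameters, uniformly on the torus.
\end{enumerate}
\end{Pro}

Each neck raises the index by one, and each rail has only regular irreducible solutions. This accounts for (1), and it shows that solutions of index $N$ do not break along the $Y_i$ as $L\to\infty$.

The same gluing theorem applies when the spherical ends of $\widehat Z_{n,i}$ are closed off by balls of positive scalar curvature. It then identifies the solutions of index zero on $\widehat Z_{n,i}$, up to any given energy, with those on the rail $W_i^n$ with its two cylindrical ends. So the weighted count of the former, evaluated on $x_i$ and $\xi_i$, equals $\xi_i(F_i^{\,n}x_i)$.

\begin{Pro}\label{product}
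For all large $L$, the data $\D_{n,L}$ are $\lambda$-regular, and $G_\lambda(\D_{n,L})$ is the coefficient of $T^\lambda$ in
\[
P_n=\prod_{i=1}^m\xi_i(F_i^{\,n}x_i).
\]
\end{Pro}

\begin{proof}
Apply Proposition \ref{necks} with $E=E(n,\lambda)$. Part (1) gives $\lambda$-regularity. By (\ref{dimension}), it also shows that the terms of (\ref{G}) with some $\kappa_i=3$ make no contribution. The other terms involve the finitely many tori of index $N$.

Let $\gamma_i$ be a solution of index zero on $\widehat Z_{n,i}$. The equation $\tau_i^t(\gamma_i)=0$ imposes two conditions on the single variable $t\leq-3$, so by transversality it has no solution. Moreover $\tau_i$ is non-zero at the limit of $\gamma_i$ as $t\to-\infty$. Hence, for large $L$, the function $\tau_i^t$ has no zero on any of the tori for any $t\leq-3$. So the terms with some $\kappa_i=2$ make no contribution.

It remains to consider $\kappa=(1,\dots,1)$. On each torus we must count a regular fibre of the map
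\[
\Bigl(\frac{\phi_1}{|\phi_1|},\dots,\frac{\phi_m}{|\phi_m|},\hol_1,\dots,\hol_r\Bigr):
U(1)^{N+1}\longrightarrow U(1)^{m+r}=U(1)^{N+1}.
\]
Proposition \ref{necks}(3) describes this map up to constant factors and a uniformly small error. The phase of $\phi_i$ is $u_0$ times the product of the parameters $u_e^{\pm1}$ along the path in the tree from the first rail to the $i$-th. The holonomy $\hol_j$ is the parameter of the $j$-th omitted edge, to the power $\pm1$, times parameters of edges of the tree.

These monomials form a triangular system, so they define an automorphism of the torus. Our map therefore has degree $\pm1$, and each torus contributes one. Summing over the tuples $(\gamma_1,\dots,\gamma_m)$ with their weights gives $P_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
Let $\lambda=\deg P_n$. By (\ref{cycles}), $\lambda\geq n\,c\cdot[h]$. Propositions \ref{invariance} and \ref{product} give $G_\lambda(\D_n)=1$. By (\ref{C0}), some moduli space $\M_z(a,b)$ for $\D_n$ with $\nu(z)\geq\lambda-C_0$ is non-empty. It is regular, so $\ind(z)\geq0$.
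\end{proof}

\section{Curvature estimates and applications}

\subsection{The scalar curvature estimate}

We now prove Theorem \ref{Theorem:1}. Fix a metric $g$ on $X$ and put $S=\int_Xs_g^2\,d\mu_g$. Fix $K>0$, an admissible class $[h]$ and a representative $h$, as in Subsection \ref{ladder}. Let $\omega$ be the $g$-harmonic representative of $[h]$. Until the last step, constants and the symbols $O$ and $o$ may depend on all these choices, but not on $n$.

We choose regular data $\D_n$ as follows. On $W^n$ the metric is the lift of $g$ and $\eta=0$, so that the equations there are unperturbed. On the ends, the metric and $\eta$ are independent of $n$. Let $(A,\Phi)$ be the solution given by Theorem \ref{existence}, and write $F=F_{A^t}$.

\begin{Lem}\label{spinor}
There is $t_0\in[2,3]$, depending on $n$, with the following property. Let $Z'=W^n\cup\{|t|\leq t_0\}$ and $Z''=\{|t|\geq t_0\}$. Then
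\begin{align}
\|F^+\|_{L^2(Z')}&\leq\sqrt{nS/8}+O(n^{1/4}),\label{Fplus}\\
I(Z'')+2K\nu(Z'')&\leq O(n^{3/4}).\label{ends}
\end{align}
\end{Lem}

\begin{proof}
Let $\psi$ be a cut-off function which equals one on $W^n\cup\{|t|\leq3\}$, vanishes for $|t|\geq4$, and depends only on $t$ on the ends. Put $\Psi=\psi^2\Phi$. The Weitzenb\"ock formula gives
\[
\int|D_A^+\Psi|^2=\int\Bigl(|\nabla_A\Psi|^2+\frac s4|\Psi|^2
+\frac12\langle\rho(F^+)\Psi,\Psi\rangle\Bigr).
\]
We substitute the equations (\ref{SW}). The term $(\Phi\Phi^*)_0$ contributes $\frac12\psi^4|\Phi|^4$ to the right side.

Let $R$ be the part of the ends where $|t|\leq4$, and let $v=\|\psi\Phi\|_{L^4(R)}$. The terms involving $d\psi$, $\eta$ and $\p$ are supported in $R$. By (\ref{tame}) and H\"older's inequality, their total is at most $C(1+v^3)$. The same bound holds for the scalar curvature term on $R$. Hence
\[
\int|\nabla_A\Psi|^2+\int_{W^n}\Bigl(\frac12|\Phi|^4+\frac s4|\Phi|^2\Bigr)+\frac12v^4\leq C(1+v^3).
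\]
Now use the pointwise inequality $\frac12|\Phi|^4+\frac s4|\Phi|^2\geq\frac14|\Phi|^4-\frac1{16}s^2$ on $W^n$, and absorb $Cv^3$ into $\frac14v^4$ and a constant. We obtain
\begin{equation}\label{L4}
\int|\nabla_A\Psi|^2+\frac14\int\psi^4|\Phi|^4\leq\frac{nS}{16}+C .
\end{equation}

For the unperturbed equations, $|F^+|=|\Phi|^2/\sqrt2$. The perturbation terms have $L^2$ norm at most $C(1+v)=O(n^{1/4})$ on the region $|t|\leq3$. So (\ref{L4}) gives (\ref{Fplus}) for every $t_0\in[2,3]$.

Let $Q(t)=\int_{\{t\}\times Y}\langle D\Phi,\Phi\rangle$, where $D$ is the Dirac operator of the slice. On the region $2\leq|t|\leq3$, (\ref{L4}) gives $\|\Phi\|_{L^2}=O(n^{1/4})$ and $\|\nabla_A\Phi\|_{L^2}=O(n^{1/2})$. We may therefore choose $t_0\in[2,3]$ with
\[
|Q(t_0)|+|Q(-t_0)|=O(n^{3/4}).
\]

On $Z''$ the solution is a downward gradient line of the perturbed Chern-Simons-Dirac functional. Twice the total drop of the functional along these lines equals
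\[
\frac14\int_{Z''}(F-2\pi iKh)\wedge(F-2\pi iKh)=-\pi^2\bigl(I(Z'')+2K\nu(Z'')\bigr),
\]
up to the values of $Q$ and $2f$ at $t=\pm t_0$ and $t=\pm\infty$. Here we have used that $h\wedge h=0$ on the ends. The drop is non-negative and $f$ is bounded, so (\ref{ends}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem:1}]
Put $e=\|F\|_{L^2(Z')}$. We bound the flux of the ends and the flux of the compact part separately.

By (\ref{Fplus}),
\[
I(Z')=\frac1{4\pi^2}\bigl(2\|F^+\|^2_{L^2(Z')}-e^2\bigr)\leq\frac{nS}{16\pi^2}-\frac{e^2}{4\pi^2}+o(n).
\]
The Euler characteristic and the signature of $W^n$ are $n$ times those of $X$. Since the index is non-negative, (\ref{index}) gives
\[
I(Z')+I(Z'')\geq n\bigl(2\chi(X)+3\sigma(X)\bigr)-C .
\]
Combining these two inequalities with (\ref{ends}), we find
\begin{equation}\label{fluxends}
\nu(Z'')\leq\frac{nB}{2K}-\frac{e^2}{8\pi^2K}+o(n),
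\qquad\text{where } B=\frac S{16\pi^2}-2\chi(X)-3\sigma(X).
\end{equation}
Note that $B$ does not depend on $K$ or $h$.

Next write $h=\omega+d\theta$ on $X$, and lift these forms to $W^n$. Let $\varphi:W^n\to[0,1]$ vanish near the boundary and equal one outside the first and last copies of $W$. On those two copies choose it independently of $n$. Then
\[
h=\varphi\,\omega+d(\varphi\theta)+\bigl((1-\varphi)h-d\varphi\wedge\theta\bigr).
\]
The exact term contributes nothing to the flux. The last term has bounded $L^2$ norm on $Z'$. Writing $\|\omega^\pm\|$ for the $L^2$ norms on $X$, we obtain
\begin{equation}\label{fluxbulk}
\nu(Z')\leq\frac{\sqrt n}{2\pi}\Bigl(\|F^+\|_{L^2(Z')}\,\|\omega^+\|+e\,\|\omega^-\|\Bigr)+Ce .
\end{equation}

Add (\ref{fluxends}) and (\ref{fluxbulk}). The terms containing $e$ satisfy
\[
e\Bigl(\frac{\sqrt n\,\|\omega^-\|}{2\pi}+C\Bigr)-\frac{e^2}{8\pi^2K}
\leq2\pi^2K\Bigl(\frac{\sqrt n\,\|\omega^-\|}{2\pi}+C\Bigr)^2
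=\frac{nK}2\|\omega^-\|^2+o(n).
\]
By Theorem \ref{existence}, the total flux is at least $n\,c\cdot[h]-C_0$. Use (\ref{Fplus}), divide by $n$, and let $n\to\infty$ through powers of $2$. The result is
\begin{equation}\label{limit}
c\cdot[\omega]\leq\frac{\sqrt S}{4\sqrt2\,\pi}\,\|\omega^+\|+\frac K2\,\|\omega^-\|^2+\frac B{2K}.
\end{equation}

For each fixed $K$ the admissible classes are dense, so (\ref{limit}) holds for every harmonic form $\omega$. Take $\omega$ to be the self-dual harmonic form $c^+$. Then $\omega^-=0$ and $c\cdot[\omega]=\|\omega\|^2=(c^+)^2$. Letting $K\to\infty$ gives $S\geq32\pi^2(c^+)^2$.
\end{proof}

\subsection{Yamabe invariants}

For symplectic summands, the hypotheses need only hold in a finite cover.

\begin{Cor}\label{virtual}
Let $X_1,\dots,X_m$ be closed symplectic 4-manifolds with canonical classes $c_1,\dots,c_m$. Suppose that each has a finite cover which is irregular and has $b^+>1$. Then (\ref{main}) holds for $X=X_1\#\cdots\#X_m\#k(S^1\times S^3)$ and $c=\sum_i c_i$.
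\end{Cor}

\begin{proof}
Irregularity and the condition $b^+>1$ pass to finite covers. So we may assume that the given cover $X_i'\to X_i$ is normal, with group $G_i$.

Let $X'\to X$ be the cover defined by the homomorphism $\pi_1(X)\to G_1\times\dots\times G_m$. It is a connected sum of copies of the $X_i'$ and of $S^1\times S^3$. The pull-back of $c$ is the sum of the canonical classes of the copies of the $X_i'$. So Theorem \ref{Theorem:1} applies to $X'$ with the pulled back metric. Passing to the cover multiplies both sides of (\ref{main}) by the degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem:2}]
For a closed 4-manifold $M$, put $\mathcal I(M)=\inf_g\int_Ms_g^2\,d\mu_g$. We use the following known facts.
\begin{itemize}
\item If $\mathcal Y(M)\geq0$ then $\mathcal I(M)=0$, and otherwise $\mathcal I(M)=\mathcal Y(M)^2$ \cite{L2,IL}.
\item $\mathcal I(M\#M')\leq\mathcal I(M)+\mathcal I(M')$ \cite{Ko,IL}.
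\item If $M$ is a K\"ahler surface of non-negative Kodaira dimension, then $\mathcal I(M)=32\pi^2c_1^2(M^{\min})$ \cite{L1,L2}.
\end{itemize}
Let $X$ be the connected sum in the theorem. These facts give
\[
\mathcal I(X)\leq32\pi^2\sum_ic_1^2(X_i^{\min}).
\]

For the reverse inequality, let $c_0\in H^2(X,\R)$ be the sum of the canonical classes of the minimal models. Let $\varepsilon$ be the sum of all the exceptional classes. Each $X_i$ has a diffeomorphism which changes the signs of its exceptional classes and fixes their orthogonal complement. So Corollary \ref{virtual} applies to both $c_0+\varepsilon$ and $c_0-\varepsilon$. Averaging the two estimates gives, for every metric,
\[
\frac1{32\pi^2}\int_Xs_g^2\,d\mu_g\geq(c_0^+)^2+(\varepsilon^+)^2\geq c_0^2=\sum_ic_1^2(X_i^{\min}).
\]
This determines $\mathcal I(X)$. It is positive because one summand is of general type, and so $\mathcal Y(X)=-\sqrt{\mathcal I(X)}$.
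\end{proof}

\subsection{Embedded surfaces and smooth structures}

\begin{proof}[Proof of Theorem \ref{Theorem:3}]
(1) We use the stretching argument of \cite{KM1}. After changing the signs of some of the $c_i$, we may assume that $c_i\cdot\Sigma\geq0$ for all $i$.

Blow up $\Sigma\cdot\Sigma$ points of $\Sigma$, and regard the new summands as part of $X_1$. By the blow-up formula \cite{FS1}, the blown-up $X_1$ has simple type, and $c_1$ plus the sum of the exceptional classes is an odd basic class of it. The proper transform of $\Sigma$ has square zero, and its pairing with the new class $c$ is $\Sigma\cdot\Sigma+\sum_ic_i\cdot\Sigma$. It therefore suffices to prove that $c\cdot\Sigma\leq2g(\Sigma)-2$ when $\Sigma$ has square zero.

Give $\Sigma$ a metric of constant curvature and area one, and give $S^1$ length one. Choose metrics $g_L$ on $X$ which contain the product $[0,L]\times S^1\times\Sigma$ and are independent of $L$ elsewhere. Then
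\[
\int_Xs_{g_L}^2\,d\mu_{g_L}=16\pi^2\bigl(2g(\Sigma)-2\bigr)^2L+O(1).
\]
Let $\omega_L$ be the harmonic representative of $c$. Its integral over each parallel copy of $\Sigma$ is $c\cdot\Sigma$. By the Cauchy-Schwarz inequality and Theorem \ref{Theorem:1},
\[
L\,(c\cdot\Sigma)^2\leq\|\omega_L\|^2=2(c^+)^2-c^2\leq\bigl(2g(\Sigma)-2\bigr)^2L+O(1).
\]
Now let $L\to\infty$.

(2) An elliptic K3 surface contains a nucleus which is disjoint from a regular fibre and whose torus $T_0$ is Lagrangian and homologically essential \cite{GM,G}. Let $E$ be the symplectic fibre sum of this K3 surface with $T^2\times T^2$ along the regular fibre. Then $E$ is irregular, because it maps to $T^2$ with essential fibre. It has $b^+>1$, and it still contains the nucleus.

Let $E_j$ be obtained from $E$ by knot surgery along $T_0$, using a fibred knot of genus $j$ \cite{FS2}. The surgered nucleus is simply connected. It has the same intersection form as before, and the same boundary, which is a homology sphere. So by Freedman's theorem \cite{Fre} all the $E_j$ are homeomorphic to $E$.

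A small perturbation of the symplectic form of $E$ makes $T_0$ symplectic with either orientation \cite{G}. These two choices give symplectic structures on $E_j$ with canonical classes $K_E\pm2j[T_0]$ \cite{FS2}, where $K_E$ is the canonical class of $E$.

For a closed 4-manifold $M$ with $b^+>0$, let $\mathcal A(M)$ be the set of classes $c'\in H^2(M,\Z)/\mathrm{Torsion}$ such that
\[
|c'\cdot\Sigma|\leq2g(\Sigma)-2
\]
for all connected embedded surfaces $\Sigma$ of positive genus and positive square. Such surfaces span $H_2(M,\R)$, so $\mathcal A(M)$ is finite. It is clearly a diffeomorphism invariant.

By (1), the set $\mathcal A(E_j\#X)$ contains the two classes $K_E\pm2j[T_0]+c$. Their difference is non-zero and divisible by $4j$. A finite subset of a lattice can have such a difference for only finitely many $j$. So each diffeomorphism type occurs only finitely often among the $E_j\#X$.
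\end{proof}

\end{document}
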